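\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{times}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\hk}{\widehat\kappa}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\title{The inviscid limit of 2D Navier--Stokes through a vortex collision: merger and failure of the Helmholtz--Kirchhoff law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

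\begin{abstract}
We follow solutions of the two-dimensional Navier--Stokes equations with fixed point-vortex initial data through a collision of the inviscid trajectories. For a family of self-similar collapses of four vortices, we prove that the inviscid limit exists for all times and is a single point vortex after the collision. We then add two or more vortices that take no part in the collision. For most viscosities, the solution stays close to the merged configuration evolving by the Helmholtz--Kirchhoff system. Along other sequences $\nu\to0$, it converges to separated point vortices that do not obey this system, so the limit is not a weak solution of the Euler equations. With seven vortices, the limit points of a single initial datum depend on an arbitrary measurable function of time. The cause is a microscopic dipole, which viscosity expels from the collision and which can carry momentum between the other vortices.
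\end{abstract}
\tableofcontents

\section{Introduction}\label{sec:intro}

Point vortices with positions $z_k(t)\in\R^2$ and circulations $2\pi\kappa_k\ne0$ move according to the Helmholtz--Kirchhoff system
\begin{equation}\label{eq:HK}
 \dot z_k=V_k(z):=\sum_{j\ne k}\kappa_jK(z_k-z_j),\qquad
 z_k(0)=z_k^0,\qquad K(x)=\frac{x^\perp}{|x|^2}.
\end{equation}
We call $\kappa_k$ the strength of the vortex. The same initial vorticity generates a unique global Navier--Stokes solution $\omega^\nu$ for each viscosity $\nu>0$ \cite{GG05}. Gallay \cite{Ga11} proved that $\omega^\nu$ converges to the point-vortex solution as $\nu\to0$, on every compact interval preceding the first collision. Collisions do occur for three or more vortices \cite{Ar79,NS79}, whereas $\omega^\nu$ remains smooth. Two questions follow. Does $\omega^\nu$ have a limit after a collision? Do its limit points still obey \eqref{eq:HK}?

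For the self-similar collapse of three vortices at $t=1$, Nguyen \cite{Ng26} extended Gallay's approximation up to $t=1-\nu^\gamma$, for every $\gamma<1$. Dolce and Tirotta \cite{DT26} independently treated small $\gamma$, and obtained vortex bursts as limits of solutions with $\nu$-dependent data. These collapse results stop before the collision, and the passage through it is stated as an open problem in \cite{Ng26}. For the system \eqref{eq:HK} itself, continuations have been studied by perturbing the data or the kernel \cite{GS26} and by adding noise \cite{GRV23}. Merging and splitting vortices also define weak Euler solutions \cite{GP22}. In these continuations, the vortices obey \eqref{eq:HK} whenever they are separated.

In this paper, we answer both questions for a family of four-vortex collisions. When the four vortices are alone, the inviscid limit exists globally in time and they merge. In the presence of two other vortices, however weak or distant, the limit does not exist and some limit points violate \eqref{eq:HK}. In all cases there is no force, and the initial datum is a finite sum of Dirac masses independent of $\nu$.

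\subsection{Setting and main results}

We identify $\R^2$ with $\CC$, so that $x^\perp=ix$ and $K(x)=i/\bar x$. The viscous problem is
\begin{equation}\label{eq:NS}
 \partial_t\omega^\nu+u^\nu\cdot\nabla\omega^\nu=\nu\Delta\omega^\nu,\qquad
 u^\nu=\frac1{2\pi}K*\omega^\nu,\qquad
 \omega^\nu(0)=2\pi\sum_k\kappa_k\delta_{z_k^0}.
\end{equation}
We have $\omega^\nu=2\pi\sum_k\kappa_kW_k$, where the probability densities $W_k$ and their centers $Z_k$ are defined by
\begin{equation}\label{eq:components}
 \partial_tW_k+u^\nu\cdot\nabla W_k=\nu\Delta W_k,\qquad W_k(0)=\delta_{z_k^0},\qquad
 Z_k(t)=\int xW_k(t,x)\dd x.
\end{equation}
We set $G(\xi)=\frac1{4\pi}e^{-|\xi|^2/4}$ and $G_\tau(x)=\tau^{-1}G(x/\sqrt\tau)$. For measures of zero mass, we use the norm
\[
 \|\omega\|_*=\sup\Big\{\int\phi\dd\omega:\ \operatorname{Lip}\phi\le1\Big\}.
\]
The colliding vortices carry the labels $0,+,-,\star$ and have strengths
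\begin{equation}\label{eq:strengths}
 \kappa_0=1,\qquad\kappa_\pm=\pm\eps,\qquad\kappa_\star=\eps^2,
\end{equation}
where $\eps>0$ is small and independent of $\nu$.

The first theorem identifies the inviscid limit through a collision.

\begin{theorem}\label{thm:merger}
For every sufficiently small $\eps>0$, the system \eqref{eq:HK} with strengths \eqref{eq:strengths} has a self-similar solution $z_k(t)=(1-t)^{\frac12-i\beta}z_k^0$ with the following property. Set
\[
 \omega^0(t)=2\pi\sum_k\kappa_k\delta_{z_k(t)}\quad(0\le t<1),\qquad
 \omega^0(t)=2\pi(1+\eps^2)\delta_0\quad(t\ge1).
\]
Then, for every $T>0$,
\begin{equation}\label{eq:merger}
 \lim_{\nu\to0}\ \sup_{0\le t\le T}\|\omega^\nu(t)-\omega^0(t)\|_*=0.
\end{equation}
Moreover, $\|W_k(t)-G_{\nu t}(\cdot-Z_k(t))\|_{L^1}\le\nu^{3/4}$ on $(0,T]$ for small $\nu$. There is an exponent $\sigma=\frac{2}{\sqrt3}\eps+O(\eps^2)$ such that, for every fixed $t>1$,
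\begin{equation}\label{eq:micro}
 |Z_0|+|Z_\star|\sim\nu^\sigma,\qquad |Z_+-Z_-|\sim\nu^\sigma,\qquad |Z_\pm|\sim\nu^{-\sigma}.
\end{equation}
\end{theorem}

We now add vortices of arbitrary nonzero strengths $\kappa_1,\dots,\kappa_N$. After the collision, we denote the position of the merged vortex by $y_0$ and the other positions by $y_1,\dots,y_N$. Their strengths are $\hk_0=1+\eps^2$ and $\hk_k=\kappa_k$ for $k\ge1$.

\begin{definition}\label{def:continuation}
A continuation of a configuration $y^c$ on $[t_c,T]$ is a solution, with distinct positions, of
\begin{equation}\label{eq:modified}
 \hk_k\dot y_k=\sum_{j\ne k}\bigl(\hk_j\hk_k+\eps^2\theta_{jk}(t)\bigr)K(y_k-y_j),\qquad y(t_c)=y^c.
\end{equation}
Here $\theta_{jk}=\theta_{kj}\ge0$ are measurable, $\theta_{0k}=0$, and $\sum_{j<k}\theta_{jk}=\mathbf 1_{[t_c,t_r)}$ for some $t_r\in[t_c,T]$. We require that no three of the positions lie on a line for $t_c\le t\le t_r$.
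\end{definition}

The second theorem shows that one initial datum produces all continuations.

\begin{theorem}\label{thm:failure}
Fix $\eps$ as in Theorem~\ref{thm:merger}, an integer $N\ge2$, nonzero strengths $\kappa_1,\dots,\kappa_N$, and points $y_0^c,\dots,y_N^c$, no three on a line. There are $t_c>0$ and a solution $z$ of \eqref{eq:HK} on $[0,t_c)$, with $N+4$ vortices, such that $z_0,z_\pm,z_\star\to y_0^c$ and $z_k\to y_k^c$ for $k\ge1$ as $t\to t_c$, and such that the following holds. For a continuation $y$ on $[t_c,T]$, set
\[
 \omega^y(t)=2\pi\sum_k\kappa_k\delta_{z_k(t)}\quad(0\le t<t_c),\qquad
 \omega^y(t)=2\pi\sum_{k=0}^N\hk_k\delta_{y_k(t)}\quad(t_c\le t\le T).
\]
\begin{enumerate}
\item[(i)] For every $T>t_c$ and every continuation $y$ on $[t_c,T]$, there is a sequence $\nu_n\to0$ such that
\begin{equation}\label{eq:failure}
 \lim_{n\to\infty}\ \sup_{0\le t\le T}\|\omega^{\nu_n}(t)-\omega^y(t)\|_*=0.
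\end{equation}
\item[(ii)] There are $\alpha\in\R\setminus\{0\}$ and a set of $N$ points on the unit circle with the following property. If $y$ is a continuation with $\theta=0$, then \eqref{eq:failure} holds for every sequence $\nu_n\to0$ such that $\nu_n^{i\alpha}$ stays at a positive distance from this set.
\end{enumerate}
\end{theorem}

For almost every $t\in(t_c,t_r)$, a continuation satisfies
\[
 \sum_k\hk_k\,y_k^\perp\cdot\dot y_k=\sum_{j<k}\hk_j\hk_k+\eps^2,
\]
while solutions of \eqref{eq:HK} satisfy this identity without the last term. For separated point vortices, \eqref{eq:HK} is equivalent to the symmetrized weak formulation of the Euler equations \cite{Sc95,GP22}. Thus $\omega^y$ is not a weak Euler solution when $t_r>t_c$. The extra term is a diagonal defect in the sense of Poupaud \cite{Po02}, and it acts on vortices that never collide.

For example, take $N=2$ and $\kappa_1=-\kappa_2=\eps$. Then the coupling between $y_1$ and $y_2$ vanishes on $(t_c,t_r)$: two opposite vortices stop propelling each other because four other vortices have collided elsewhere. Varying $t_r$ gives a continuum of limit points from six vortices. For $N\ge3$, the limit points depend on arbitrary functions of time.

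In our examples the vortex cores never overlap, and the merger is a statement about the limit measure. The centers stay at distances $\gtrsim\nu^\sigma$, so the four-vortex analogue of the theorem of \cite{Ng26} fails for $\gamma>2\sigma$. We do not determine the limit after a three-vortex collapse, where the cores are expected to meet.

\subsection{Idea of the proof}

\paragraph{The viscous center law.}
In Section~\ref{sec:pde}, we show that the centers obey $\dot Z=V(Z)+c_0\nu^2t^2U(Z)$, up to smaller errors, as long as their distances exceed $\nu^{1/100}$. Corrections of this type appear in \cite{Ga11,DoGa24,Ng26}. We need them along arbitrary trajectories and over a number of turnover times that is a power of $1/\nu$. For this purpose, we compare the energy of each vortex with that of the heat kernel. Energy deficits were used to confine Euler vortices by Meyer \cite{Me25}, and our bound on the variance uses an idea of Yan and Yao \cite{YY22}. The tail estimate follows the iteration of \cite{Ma98,ISG99}, with a correction for the strain in the spirit of \cite{Zb21}. For an entropy approach on fixed collision-free intervals, see \cite{Ent26}.

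\paragraph{An unstable collapse.}
In Section~\ref{sec:ode}, we construct a collapse in which the dipole $z_\pm$ spirals into $z_0$ and carries $z_\star$ at its front stagnation point. This position is unstable, at a rate about $1/\eps$ times the rate of collapse. Once $z_\star$ is dislodged, the dipole sheds it, misses $z_0$, and escapes. In Section~\ref{sec:passage}, we prove that the viscous correction triggers this process when the cluster has size $\nu^\sigma$. The dipole leaves with speed of order $\nu^{-\sigma}$, in a direction that rotates like $\nu^{i\alpha}$.

\paragraph{Steering by the viscosity.}
The dipole tends to zero in $\|\cdot\|_*$, but the product of its impulse and its speed does not. If it travels back and forth between two vortices, it therefore exerts a finite force on them. In Section~\ref{sec:dipole}, we use nested intervals of viscosities to prescribe about $\nu^{-\sigma}$ successive encounters, and we obtain \eqref{eq:modified} by averaging. Dipole scattering is classical \cite{Ar79,AGO24}. Fast messengers and nested selections of data are familiar from singular solutions of the $N$-body problem \cite{MM75,Xi92}.

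\paragraph{Notation.}
We set $\av x=\sqrt{1+|x|^2}$, and $x\cdot x'$ is the real scalar product. We write $A\sim B$ when $A\lesssim B\lesssim A$. Dots denote derivatives in $t$, and primes on dynamical variables denote derivatives in a rescaled time $s$. Constants never depend on $\nu$. They may depend on $\eps$, except in Section~\ref{sec:ode}. The Hamiltonian of \eqref{eq:HK} is $\mathcal H(z)=-\sum_{j<k}\kappa_j\kappa_k\log|z_j-z_k|$.

\section{The viscous center law}\label{sec:pde}

In this section, the strengths and the distinct initial positions are arbitrary. We write $z_{kj}=z_k-z_j$, define the profiles by $w_k(t,\xi)=\nu t\,W_k(t,Z_k+\sqrt{\nu t}\,\xi)$, and set
\begin{equation}\label{eq:U}
 S_k(z)=\sum_{j\ne k}\frac{\kappa_j}{z_{kj}^2},\qquad
 U_k(z)=i\sum_{j\ne k}\frac{\kappa_j}{\bar z_{kj}^{\,3}}\Bigl(\frac{S_j}{\kappa_j}+\frac{S_k}{\kappa_k}\Bigr).
\end{equation}

\begin{proposition}\label{prop:centers}
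Fix $T>0$. Let $T_\nu\le T$ be maximal such that $|Z_{kj}|\ge\nu^{1/100}$ on $[0,T_\nu]$ for all $j\ne k$. For sufficiently small $\nu$ and $0<t\le T_\nu$,
\begin{equation}\label{eq:coarse}
 \|\av\xi^5(w_k-G)\|_{L^1}\le\nu^{3/4},\qquad |\dot Z-V(Z)|\le\nu^{3/2}.
\end{equation}
There are an absolute constant $c_0>0$ and a Lipschitz path $\widetilde Z$ with $\widetilde Z(0)=z^0$ such that, on the same interval,
\begin{equation}\label{eq:fine}
 |\widetilde Z-Z|\le\nu^{5/2},\qquad
 \Bigl|\frac{\dd\widetilde Z}{\dd t}-V(\widetilde Z)-c_0\nu^2t^2U(\widetilde Z)\Bigr|\le\nu^{11/5}.
\end{equation}
Finally, $Z$ is jointly continuous in $\nu>0$ and $t\ge0$.
\end{proposition}

\subsection{Comparison with the heat kernel}

We use three known results. First, \eqref{eq:NS} and \eqref{eq:components} have unique solutions that are continuous in $L^1\cap L^\infty$ for $t>0$, bounded in $L^1$, and attain their data weakly. They are smooth with Gaussian decay for $t>0$ \cite{GG05,Ga11}.

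Second, fix $t_0>0$ before the first collision in \eqref{eq:HK}. Gallay's theorem \cite{Ga11} gives, for some $c>0$ and small $\nu$,
\begin{equation}\label{eq:Gallay}
 \|e^{c|\xi|}(w_k-G)\|_{L^2}\lesssim\nu t,\qquad 0<t\le t_0,
\end{equation}
and $Z\to z$ uniformly on $[0,t_0]$. The profiles in \cite{Ga11} are centered at regularized point vortices. Their first moments are $O(\nu t)$, so recentering preserves the estimate.

Third, write $f\prec g$ if $\sup_{|A|=a}\int_Af\le\sup_{|A|=a}\int_Ag$ for all $a>0$. A nonnegative solution $W$ of a convection--diffusion equation with smooth, bounded, divergence-free drift satisfies $W(t)\prec G_{\nu(t-t')}*W(t')^*$, where $W^*$ is the symmetric decreasing rearrangement \cite{ALT90,GGL05}. For a probability density, the right-hand side is $\prec G_{\nu(t-t')}$. Letting $t'\to0$, we obtain $w_k\prec G$. Consequently,
\begin{equation}\label{eq:domination}
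 \|w_k\|_{L^p}\le\|G\|_{L^p}\quad(1\le p\le\infty),\qquad \int w_k\log w_k\le\int G\log G.
\end{equation}
Combining $w_k\prec G$ with the Riesz rearrangement inequality, we also obtain, for every nonincreasing $\mathsf k\ge0$,
\begin{equation}\label{eq:Riesz}
 \iint\mathsf k(|x-x'|)W_k(x)W_k(x')\le\iint\mathsf k(|x-x'|)G_{\nu t}(x)G_{\nu t}(x').
\end{equation}
By truncation, this also holds for $\mathsf k=-\log$.

Since $\|K*f\|_{L^\infty}^2\lesssim\|f\|_{L^1}\|f\|_{L^\infty}$, we have $|K*W_k|\lesssim(\nu t)^{-1/2}$. Differentiating the moments of $W_k$, we deduce, for bounded $\nu$ and each $p\ge2$,
\begin{equation}\label{eq:moments}
 \int|x-z_k^0|^pW_k\lesssim(t/\nu)^{p/2},\qquad \int\av\xi^pw_k\lesssim\nu^{-p}.
\end{equation}
These bounds and parabolic regularity make the solutions compact as $\nu$ tends to a positive value. Every limit solves \eqref{eq:NS} and \eqref{eq:components} with the same data. Uniqueness and \eqref{eq:moments} then give the continuity assertion of Proposition~\ref{prop:centers}.

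\subsection{Multipole expansions}

We set
\[
 r=\nu^{2/5},\qquad d=\nu^{1/100},\qquad m_k(\varrho,t)=\int_{|x-Z_k|>\varrho}W_k(t,x)\dd x.
\]
We work on the maximal initial subinterval of $(0,T_\nu]$ on which, for all $k$,
\begin{equation}\label{eq:bootstrap}
 \|\av\xi^5(w_k-G)\|_{L^1}\le\nu^{3/4},\qquad m_k(r,t)\le t\nu^{40}.
\end{equation}
By \eqref{eq:Gallay}, it contains $(0,t_0]$. Both quantities are continuous in $t>0$, so it suffices to improve \eqref{eq:bootstrap} for $t\ge t_0$.

By \eqref{eq:domination}, \eqref{eq:moments}, and \eqref{eq:bootstrap}, the part of $W_k$ outside the disc $|x-Z_k|\le r$ induces a velocity $O(\nu^{19})$ and contributes $O(\nu^{15})$ to $\int\av\xi^5w_k$. Its contribution to logarithmic interactions is also $O(\nu^{15})$. We call such terms negligible.

Inside a disc, we use the mean-value property. If $F$ is harmonic on $|x|\le\varrho$ and $|F(x)|\le M|x|^n$ with $1\le n\le5$, then its integral against $G_{\nu t}$ over this disc vanishes. Hence
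\begin{equation}\label{eq:harmonic}
 \Bigl|\int_{|x|\le\varrho}F(x)W_k(Z_k+x)\dd x\Bigr|\lesssim M\nu^{\frac n2+\frac34}.
\end{equation}
We define the complex quadrupole moment and the external velocity by
\[
 Q_k=\int(x-Z_k)^2W_k\dd x,\qquad
 b_k(x)=\sum_{j\ne k}\kappa_j(K*W_j)(Z_k+x)-\dot Z_k.
\]
By \eqref{eq:bootstrap}, we have $|Q_k|\lesssim\nu^{7/4}$. We also set $\mathsf S_k(x)=-\frac12\Re(S_k(Z)x^2)$.

\begin{lemma}\label{lem:multipole}
Under \eqref{eq:bootstrap}, we have
\begin{gather}
 \dot Z_k=V_k(Z)+i\sum_{j\ne k}\kappa_j\frac{\bar Q_j+\bar Q_k}{\bar Z_{kj}^{\,3}}+O(\nu^{9/4}d^{-4})
 =V_k(Z)+O(\nu^{7/4}d^{-3}),\label{eq:center-expansion}\\
 b_k(x)=\nabla^\perp\mathsf S_k(x)+O\bigl((|x|^2+\nu^{7/4})d^{-3}\bigr),\qquad|x|\le r,\label{eq:external}\\
 \iint\log|x-x'|\,W_k(x)W_j(x')=\log|Z_{kj}|+O(\nu^{7/4}d^{-2}),\qquad j\ne k.\label{eq:interaction}
\end{gather}
\end{lemma}

\begin{proof}
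For $|x-Z_j|\ge d/2$, we expand $K(x-x')$ to second order in $x'-Z_j$. Applying \eqref{eq:harmonic} to the remainder, we obtain
\[
 (K*W_j)(x)=\frac i{\bar x-\bar Z_j}+\frac{i\bar Q_j}{(\bar x-\bar Z_j)^3}+O(\nu^{9/4}d^{-4}).
\]
Since $K$ is odd, $\dot Z_k=\sum_{j\ne k}\kappa_j\int(K*W_j)W_k$. We insert the last formula on $|x-Z_k|\le r$, expand in $x-Z_k$, and use \eqref{eq:harmonic} again. This gives \eqref{eq:center-expansion}. Subtracting \eqref{eq:center-expansion} from the same formula, and using $\nabla^\perp\mathsf S_k(x)=-i\bar S_k\bar x$, we obtain \eqref{eq:external}. For \eqref{eq:interaction}, we expand the logarithm to first order in each variable and use \eqref{eq:harmonic} with $n=2$.
\end{proof}

\subsection{Energy and entropy}

\begin{lemma}\label{lem:entropy}
Under \eqref{eq:bootstrap}, we have $\|\av\xi^5(w_k-G)\|_{L^1}\lesssim\nu^{0.755}$ for $t\ge t_0$.
\end{lemma}

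\begin{proof}
We set $E(W)=-\frac12\iint\log|x-x'|\,W(x)W(x')$ and
\[
 \mathcal D=\sum_k\kappa_k^2\bigl(E(G_{\nu t})-E(W_k)\bigr),\qquad
 \mathcal I=-\sum_{j<k}\kappa_j\kappa_k\iint\log|x-x'|\,W_k(x)W_j(x').
\]
Each term of $\mathcal D$ is nonnegative by \eqref{eq:Riesz}, and tends to zero as $t\to0$ by \eqref{eq:Gallay}. The energy identity $\frac{\dd}{\dd t}E(W)=-2\pi\nu\|W\|_{L^2}^2$ holds both for $W=\sum_k\kappa_kW_k$ and for $W=G_{\nu t}$. Using \eqref{eq:domination}, we obtain
\begin{align*}
 \frac{\dd}{\dd t}(\mathcal D-\mathcal I)
 &=2\pi\nu\Bigl(\Bigl\|\sum_k\kappa_kW_k\Bigr\|_{L^2}^2-\sum_k\kappa_k^2\|G_{\nu t}\|_{L^2}^2\Bigr)\\
 &\le2\pi\nu\sum_{j\ne k}\kappa_j\kappa_k\int W_jW_k
 \le\frac Ct\sum_km_k(r,t)\le C\nu^{40}.
\end{align*}
By Lemma~\ref{lem:multipole} and $\nabla\mathcal H\cdot V=0$, we have $|\mathcal I-\mathcal H(Z)|+|\frac{\dd}{\dd t}\mathcal H(Z)|\lesssim\nu^{7/4}d^{-4}$. Therefore $\mathcal D\lesssim\nu^{1.71}$.

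To bound the variance, consider
\[
 \widetilde{\mathsf k}(\rho)=\log\frac{2r}\rho+\frac{\rho^2}{8r^2}-\frac12,\qquad
 \mathsf k=\widetilde{\mathsf k}\,\mathbf 1_{(0,2r]}.
\]
The function $\mathsf k$ is nonincreasing, and $0\le\widetilde{\mathsf k}-\mathsf k\le\frac{\rho^2}{8r^2}\mathbf 1_{\rho>2r}$. Hence \eqref{eq:Riesz} holds for $\widetilde{\mathsf k}$ up to a negligible error. Explicitly,
\[
 \frac{\nu t}{4r^2}\Bigl(\int|\xi|^2w_k-4\Bigr)\le2\bigl(E(G_{\nu t})-E(W_k)\bigr)+O(\nu^{15})\lesssim\nu^{1.71}.
\]
The relative entropy dominates the squared Hellinger distance. Using \eqref{eq:domination}, we obtain, for $t\ge t_0$,
\[
 \int(\sqrt{w_k}-\sqrt G)^2\le\int w_k\log\frac{w_k}G\le\frac14\Bigl(\int|\xi|^2w_k-4\Bigr)\lesssim\nu^{1.51}.
\]
Finally, $|w_k-G|\le2\sqrt G\,|\sqrt{w_k}-\sqrt G|+(\sqrt{w_k}-\sqrt G)^2$. The region $|\xi|\le r/\sqrt{\nu t}\lesssim\nu^{-1/10}$ thus contributes at most $C(\nu^{0.755}+\nu^{1.01})$ to the weighted norm. Its complement is negligible.
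\end{proof}

\subsection{Tail estimates}

\begin{lemma}\label{lem:tails}
Under \eqref{eq:bootstrap}, we have $m_k(r,t)\lesssim\nu^{45}$ for $t\ge t_0$.
\end{lemma}

\begin{proof}
We place the origin at $Z_k(t)$ and take $8^{-300}r\le\varrho\le r$. Let $\chi:\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[-\frac12,\infty)$. We define
\[
 \varphi(t,x)=\chi\Bigl(\log\frac{|x|}\varrho+\frac{\mathsf S_k(x)}{\kappa_k}\Bigr)\quad(|x|\le\varrho),\qquad\varphi=1\quad(|x|>\varrho).
\]
Since $|\mathsf S_k|\lesssim r^2d^{-2}$ on this disc, $\varphi$ is smooth and vanishes for $|x|\le\varrho/4$. Moreover, $|\nabla^n\varphi|\lesssim\varrho^{-n}$ and $|\partial_t\varphi|\lesssim r^2d^{-4}$. By construction,
\begin{equation}\label{eq:streamlines}
 (\kappa_kK+\nabla^\perp\mathsf S_k)\cdot\nabla\varphi=0.
\end{equation}
We have
\[
 \frac{\dd}{\dd t}\int\varphi W_k=\int\bigl(\partial_t\varphi+\nu\Delta\varphi+(b_k+\kappa_kK*W_k)\cdot\nabla\varphi\bigr)W_k.
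\]
Split $W_k=W^{\rm in}+W^{\rm out}$ at $|x|=\varrho/8$. By \eqref{eq:bootstrap}, $\int|x|^nW^{\rm out}\lesssim\nu^{7/4}\varrho^{n-2}$ for $n=0,1$. Expanding the kernel to first order and using \eqref{eq:harmonic}, we obtain
\[
 K*W^{\rm in}=K+O(\nu^{7/4}\varrho^{-3})\qquad\text{for }|x|\ge\varrho/4.
\]
For the outer part, $W_k=W^{\rm out}$ on the support of $\nabla\varphi$. Symmetrizing, we obtain
\[
 \Bigl|\int W_k\,(K*W^{\rm out})\cdot\nabla\varphi\Bigr|\lesssim\varrho^{-2}m_k(\varrho/8,t)^2\lesssim\nu^{7/4}\varrho^{-4}m_k(\varrho/8,t).
\]
Together with \eqref{eq:external} and \eqref{eq:streamlines}, these bounds give
\[
 \frac{\dd}{\dd t}\int\varphi W_k\lesssim\Bigl(\frac{r^2}{d^4}+\frac\nu{r^2}+\frac r{d^3}+\frac{\nu^{7/4}}{r^4}\Bigr)m_k(\varrho/8,t)\lesssim\nu^{3/20}m_k(\varrho/8,t).
\]
By \eqref{eq:Gallay}, $m_k(\varrho/8,t_0)\lesssim\nu^{45}$. Thus
\[
 m_k(\varrho,t)\lesssim\nu^{45}+\nu^{3/20}\sup_{t_0\le t'\le t}m_k(\varrho/8,t').
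\]
Iterating $300$ times from $\varrho=r$, we obtain the claim.
\end{proof}

Lemmas~\ref{lem:entropy} and \ref{lem:tails} show that \eqref{eq:bootstrap} holds on all of $(0,T_\nu]$. With \eqref{eq:center-expansion}, this proves \eqref{eq:coarse}.

\subsection{The quadrupole correction}

We compute $Q_k$ by testing the profile equation against one complex-valued function.

\begin{lemma}\label{lem:dual}
There are $c_0>0$ and a smooth $\phi:\R^2\to\CC$, with $\int\phi G=0$ and $|\nabla^n\phi|\lesssim\av\xi^{4-n}$ for $n\le2$, such that, for all smooth rapidly decaying $f$,
\[
 \int\bigl(f\,(K*G)+G\,(K*f)\bigr)\cdot\nabla\phi=\int\xi^2f,\qquad
 \int G\,\nabla^\perp\mathsf S_k\cdot\nabla\phi=-c_0\bar S_k.
\]
\end{lemma}

\begin{proof}
With $\rho=|\xi|$, we have $K*G=\Omega\xi^\perp$, where $\Omega=(1-e^{-\rho^2/4})/\rho^2$. Set
\[
 h=\frac{\pi G}\Omega=\frac{\rho^2/4}{e^{\rho^2/4}-1}.
\]
On bounded radial functions on $\R^6$, the positive operator $g\mapsto(-\Delta)^{-1}(hg)$ has norm $\frac14\int_0^\infty\rho h\dd\rho=\pi^2/12<1$. The equation $g=1+(-\Delta)^{-1}(hg)$ therefore has a smooth solution $g\ge1$, and $\partial_\rho^n(g-1)=O(\rho^{-4-n})$ at infinity. On $\R^2$, we set $\phi=\xi^2g/(2i\Omega)$, so that $\Omega\partial_\theta\phi=\xi^2g$.

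Integrating by parts, we have $\int G\,\nabla^\perp\psi\cdot\nabla\phi=\frac12\int\psi G\partial_\theta\phi$ for $\psi$ of polynomial growth. The choice $\psi=\mathsf S_k$ gives the second identity, with $c_0=\frac18\int|\xi|^4gG/\Omega$. The choice $\psi=\log|\cdot|*f$ shows that the first integral equals $\int f\Psi$, where
\[
 \Psi=\xi^2g+\frac1{2\pi}\log|\cdot|*(h\xi^2g).
\]
We have $\Delta\Psi=\xi^2(\partial_\rho^2g+5\rho^{-1}\partial_\rho g+hg)=0$, and $\Psi-\xi^2$ vanishes at infinity. Hence $\Psi=\xi^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:centers}]
Only \eqref{eq:fine} remains. Set $f=w_k-G$ and $A_k=\int\phi w_k=O(\nu^{3/4})$. From \eqref{eq:components}, we obtain
\[
 \dot A_k=\frac{\kappa_k}{\nu t}\int w_k(K*w_k)\cdot\nabla\phi
 +\int w_k\frac{b_k(\sqrt{\nu t}\,\xi)}{\sqrt{\nu t}}\cdot\nabla\phi
 +\frac1t\int f\,(\Delta\phi-\tfrac12\xi\cdot\nabla\phi).
\]
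Since $|K(\xi-\xi')\cdot(\nabla\phi(\xi)-\nabla\phi(\xi'))|\lesssim\av\xi^2+\av{\xi'}^2$, the part of the first integral that is quadratic in $f$ is $O(\nu^{3/2})$. By Lemma~\ref{lem:dual}, this integral equals $Q_k/(\nu t)+O(\nu^{3/2})$. By \eqref{eq:external} and Lemma~\ref{lem:dual}, the second integral equals $-c_0\bar S_k+O(\nu^{1/2}d^{-3})$, apart from a tail of size $O(\nu^{14}/t)$. The last integral is $O(\nu^{3/4})$. Multiplying by $\nu^2t^2/\kappa_k$, we obtain
\[
 Q_k=c_0\nu^2t^2\frac{\bar S_k}{\kappa_k}+\dot B_k+O(\nu^{5/2}d^{-3}),\qquad
 B_k:=\frac{\nu^2t^2A_k}{\kappa_k}=O(\nu^{11/4}t^2).
\]
We define $\widetilde Z_k=Z_k-i\sum_{j\ne k}\kappa_j(\bar B_j+\bar B_k)\bar Z_{kj}^{-3}$ and substitute into \eqref{eq:center-expansion}. The largest error is $\nu^{9/4}d^{-4}=\nu^{2.21}$, and \eqref{eq:fine} follows.
\end{proof}

\section{A four-vortex collapse and its unstable manifold}\label{sec:ode}

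We now study \eqref{eq:HK} with strengths \eqref{eq:strengths}. We write
\begin{equation}\label{eq:coordinates}
 z_\pm=y_0+X\pm\eps D,\qquad z_\star=y_0+Y,\qquad z_0=y_0-\eps^2Y.
\end{equation}
Thus $y_0$ is the center of vorticity of the pair $z_0,z_\star$. The dipole has position $P=y_0+X$ and heading $e=-iD/|D|$, and its self-induced velocity is $e/(2|D|)$. We define the shape and the rescaled time by
\begin{equation}\label{eq:shape}
 \Xi=(q,\zeta)=\Bigl(\frac DX,\frac{Y-X}{\eps D}\Bigr),\qquad\dd s=\frac{\dd t}{\eps|D|^2}.
\end{equation}
By invariance under similarities, \eqref{eq:HK} reduces to
\begin{equation}\label{eq:reduced}
 \Xi'=F_\eps(\Xi),\qquad D'=a_\eps(\Xi)D.
\end{equation}
The field $U$ commutes with rotations and has degree $-5$. It therefore contributes to $\Xi'$ a term of the form $|D|^{-4}\mathsf U(\Xi)$.

\begin{proposition}\label{prop:collapse}
For sufficiently small $\eps>0$, $F_\eps$ has a zero $\Xi_\eps=(q_0,\zeta_0)+O(\eps)$, where $q_0=-\frac14-\frac i2$ and $\zeta_0=-i\sqrt3$, with the following properties.
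\begin{enumerate}
\item[(i)] We have $a:=a_\eps(\Xi_\eps)=\eps(-\frac14+\frac{7i}{16})+O(\eps^2)$. In particular, $\Xi_\eps$ is the shape of a self-similar collapse.
\item[(ii)] The linearization of $F_\eps$ at $\Xi_\eps$ has a simple real eigenvalue $\mu=\frac{\sqrt3}4+O(\eps)$, and its other eigenvalues have smaller real parts. The spectral projection of $\mathsf U(\Xi_\eps)$ associated with $\mu$ is nonzero.
\item[(iii)] Consider a solution whose shape lies on either branch of the strong unstable manifold associated with $\mu$. It is global forward in time, and as $t\to\infty$,
\[
 X\cdot e\to\infty,\qquad D\to D_\infty\ne0,\qquad |Y|\to Y_\infty\in(0,3|D_\infty|).
\]
\end{enumerate}
\end{proposition}

\subsection{The self-similar solution}

For $|X|\sim|Y|\sim|D|\sim1$ and $\zeta$ away from $\pm1$, we obtain from \eqref{eq:HK}
\begin{equation}\label{eq:XDY}
 \begin{aligned}
 \dot X&=\frac i{\bar X}-\frac i{2\bar D}+\frac{i\eps\bar\zeta}{\bar D(1-\bar\zeta^2)}+O(\eps^2),\\
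 \dot D&=-\frac{i\bar D}{\bar X^2}+\frac i{\bar D(1-\bar\zeta^2)}+O(\eps^2),\qquad
 \dot Y=\frac i{\bar Y}+\frac{2i}{\bar D(\bar\zeta^2-1)}+O(\eps^2).
 \end{aligned}
\end{equation}
We introduce
\[
 \psi(\zeta)=\log\Bigl|\frac{\zeta-1}{\zeta+1}\Bigr|+\frac{\Re\zeta}2,\qquad
 f(\zeta)=\frac2{\zeta^2-1}+\frac12,\qquad\nabla^\perp\psi=i\bar f.
\]
Using $D'/D=\eps\bar D\dot D$ and $\zeta'=\bar D(\dot Y-\dot X)-\zeta D'/D$, we obtain, for bounded $\zeta$,
\begin{equation}\label{eq:fast}
 \begin{aligned}
 a_\eps&=i\eps\Bigl(\frac1{1-\bar\zeta^2}-\bar q^2\Bigr)+O(\eps^2),\\
 q'&=i\eps q\Bigl(\frac1{1-\bar\zeta^2}-\bar q^2-|q|^2+\frac q2\Bigr)+O(\eps^2),\\
 \zeta'&=\nabla^\perp\psi(\zeta)+\eps g_\eps(q,\zeta),\qquad
 g_\eps=i\bar q^2(\zeta-\bar\zeta)-i\frac{\zeta+\bar\zeta}{1-\bar\zeta^2}+O(\eps).
 \end{aligned}
\end{equation}
All terms are smooth in $(\eps,q,\zeta)$, including at $\eps=0$. The zeros of $f$ are $\pm i\sqrt3$, and
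\begin{equation}\label{eq:f-values}
 \partial_\zeta f(\zeta_0)=\frac{i\sqrt3}4,\qquad\partial_\zeta^2f(\zeta_0)=\frac12.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:collapse}(i) and (ii)]
By the implicit function theorem, we solve $\zeta'=0$ for $\zeta=\zeta_0+O(\eps)$ as a function of $q$ near $q_0$. At such points,
\[
 \frac{q'}\eps=iq\Bigl(2\Re q+\frac12\Bigr)\Bigl(\frac12-\bar q\Bigr)+O(\eps),\qquad
 \frac{\Re q'}\eps=-\Bigl(\Re q+\frac14\Bigr)\Im q+O(\eps).
\]
We fix $\Im q=-\frac12$ and solve $\Re q'=0$ for $\Re q=-\frac14+O(\eps)$. Since $\sum_{j<k}\kappa_j\kappa_k=0$, the Hamiltonian depends only on the shape, and
\[
 \eps^{-2}\mathcal H-\log(2\eps)=\log|q|-2\Re q+O(\eps)\qquad\text{in }C^1.
\]
Its derivative with respect to $\Im q$ is nonzero at $q_0$. Conservation of $\mathcal H$ therefore forces $\Im q'=0$ as well. This gives $\Xi_\eps$, and the value of $a$ follows from $\bar q_0^2=-\frac3{16}-\frac i4$. Along the corresponding solution, $\frac{\dd}{\dd t}|D|^2=2\Re a/\eps$ is a negative constant. The four vortices thus collapse self-similarly to their center of vorticity.

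At $\eps=0$, the linearization is $(\delta q,\delta\zeta)\mapsto(0,\frac{\sqrt3}4\overline{\delta\zeta})$. Its eigenvalues are $0,0,\pm\frac{\sqrt3}4$, and its unstable direction is $(0,1)$. It remains to compute $\mathsf U$. At $D=1$, we have $S_\star/\kappa_\star=-\eps^{-3}\partial_\zeta f+O(\eps^{-2})$, and $S_k/\kappa_k=O(\eps^{-2})$ for $k\ne\star$. Hence
\[
 U_\star=-\frac i2\eps^{-5}\,\partial_\zeta f\,\overline{\partial_\zeta^2f}+O(\eps^{-4}),\qquad U_k=O(\eps^{-4})\quad(k\ne\star).
\]
By \eqref{eq:shape} and \eqref{eq:f-values}, $\eps^5\mathsf U(\Xi_\eps)=(0,\frac{\sqrt3}{16})+O(\eps)$. We obtain (ii) by perturbing a simple eigenvalue.
\end{proof}

\subsection{Escape of a dipole}

\begin{lemma}\label{lem:escape}
Let $e=-iD/|D|$ and $\mathsf p=X\cdot e/|D|$. Assume that, on an interval $[t_1,t_2]$,
\begin{equation}\label{eq:far}
 \Bigl|\dot X-\frac e{2|D|}\Bigr|\le\frac A{|X|},\qquad\Bigl|\frac{\dot D}D\Bigr|\le\frac A{|X|^2}.
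\end{equation}
If $\mathsf p(t_1)>8A$, then $X\cdot e$ is strictly increasing, $\dot{\mathsf p}\ge\frac1{4|D|^2}$, and $\int_{t_1}^{t_2}|X|^{-2}\dd t\le4/\mathsf p(t_1)$.
\end{lemma}

\begin{proof}
We have $\mathsf p=-\Im(X/D)$ and $|X|\ge\mathsf p|D|$. Both $|D|\dot{\mathsf p}$ and $\frac{\dd}{\dd t}(X\cdot e)$ are at least $\frac1{2|D|}-\frac{2A}{|X|}$, which is at least $\frac1{4|D|}$ while $\mathsf p\ge8A$. This condition therefore persists, and $|X|^{-2}\le4\dot{\mathsf p}/\mathsf p^2$.
\end{proof}

For the four vortices, suppose that $|Y|+|D|\le|X|/4$. Then \eqref{eq:far} holds with an absolute constant $A_0\ge1$. So does
\begin{equation}\label{eq:far-pair}
 \Bigl|\frac{\dd}{\dd t}\log|Y|\Bigr|\le\frac A{|X|^2},
\end{equation}
because the mutual interaction of $z_0$ and $z_\star$ preserves their distance. Suppose that at some time
\begin{equation}\label{eq:outgoing}
 \mathsf p\ge100A_0,\qquad|Y|\le2|D|.
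\end{equation}
By Lemma~\ref{lem:escape}, the later variations of $\log D$ and $\log|Y|$ are at most $1/25$, so the inequality $|Y|+|D|\le|X|/4$ persists. Thus \eqref{eq:outgoing} implies the conclusion of Proposition~\ref{prop:collapse}(iii).

\subsection{The unstable manifold}

We first show that the weakest vortex leaves the dipole.

\begin{lemma}\label{lem:shedding}
As $\eps\to0$, each branch of the strong unstable manifold passes through a point $(q_0,10i)+o(1)$.
\end{lemma}

\begin{proof}
Write $\zeta=x_1+ix_2$. The zero set of $\psi$ consists of the imaginary axis and Kelvin's oval $|\zeta|^2+1=2x_1\coth(x_1/2)$. At $\eps=0$, we have $q=q_0$, and the two branches $\zeta^0(s)$ are the halves of the oval. They run from $-i\sqrt3$ to the saddle $i\sqrt3$. We must show that the perturbed branches pass on the outer side of this saddle.

By the strong unstable manifold theorem with parameters, we can parametrize each branch so that it converges locally uniformly to $(q_0,\zeta^0)$ and $|\Xi(s)-\Xi_\eps|\lesssim e^{s/3}$ for $s\le0$. Along it, $\frac{\dd}{\dd s}\psi(\zeta)=\eps\nabla\psi\cdot g_\eps$. At $\Xi_\eps$, the right-hand side vanishes and $\psi=O(\eps^2)$. By dominated convergence, we obtain, for fixed $s_1$,
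\[
 \psi(\zeta(s_1))=\eps\bigl(\mathcal M(s_1)+o(1)\bigr),\qquad
 \mathcal M(s_1)=\int_{-\infty}^{s_1}\nabla\psi(\zeta^0)\cdot g_0(q_0,\zeta^0)\dd s.
\]
The number $\mathcal M(\infty)$ is the flux of $g_0$ across the half oval, in the direction of $\nabla\psi$. This direction is outward for $x_1>0$ and inward for $x_1<0$. We have
\[
 g_0(q_0,\zeta)=\frac i2x_2+g^{\rm rev},\qquad
 g^{\rm rev}=-\frac{3i}{16}(\zeta-\bar\zeta)-i\frac{\zeta+\bar\zeta}{1-\bar\zeta^2}.
\]
The function $\nabla\psi\cdot g^{\rm rev}=\Re(fg^{\rm rev})$ is odd in $x_2$ and contributes nothing. The field $\frac i2x_2$ has divergence $\frac12$ and is tangent to the imaginary axis, so its outward flux across each half oval is positive. Thus $\mathcal M(\infty)$ is nonzero and has the sign of $x_1$.

Since $\psi$ is odd in $x_1$, the function $v=\psi/x_1$ is smooth near $i\sqrt3$, and $\partial_2v>0$ there. In the coordinates $(x_1,v)$, the equation becomes
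\[
 x_1'=-(\partial_2v)x_1+O(\eps),\qquad v'=(\partial_2v)v+O(\eps).
\]
As $\eps\to0$, $v(s_1)/\eps$ tends to $\mathcal M(s_1)/\Re\zeta^0(s_1)$, and this quotient tends to $+\infty$ with $s_1$. We fix $s_1$ large. Then $v>0$ and $v'\sim v$ from time $s_1$ on, so $v$ reaches a fixed small value after a time comparable to $\log(1/\eps)$. At that time, $x_1=o(1)$ and $q=q_0+o(1)$. The orbit then follows the half axis $x_1=0$, $x_2>\sqrt3$, on which the limiting equation is $x_2'=\frac{x_2^2-3}{2(x_2^2+1)}>0$. It reaches $10i+o(1)$ in bounded time.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:collapse}(iii)]
At the point given by Lemma~\ref{lem:shedding}, we normalize $t=0$ and $X=1$. Then $(X,D,Y)\to(1,q_0,1)$ as $\eps\to0$. While $|\zeta|\ge5$ and $(X,D,Y)$ is near this point, the velocities in \eqref{eq:XDY} are bounded and
\[
 \frac{\dd}{\dd t}(Y-X)=\frac i{2\bar D}\Bigl(1+\frac4{\bar\zeta^2-1}\Bigr)+O(\eps+|Y-X|).
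\]
Since $|q_0|^2=\frac5{16}$, the quantity $\Im((Y-X)/q_0)$ increases at rate at least one from its initial value $(10+o(1))\eps$. Hence $|\zeta|\ge8+t/(2\eps)$ on an interval $[0,t_1]$ independent of $\eps$. On this interval, the terms containing $\zeta$ in \eqref{eq:XDY} tend to zero in $L^1$. The solution therefore converges to that of
\begin{equation}\label{eq:model}
 \dot X=\frac i{\bar X}-\frac i{2\bar D},\qquad\dot D=-\frac{i\bar D}{\bar X^2},\qquad Y=e^{it},\qquad(X,D)(0)=(1,q_0).
\end{equation}
By continuous dependence, the convergence extends to every compact interval, provided that the solution of \eqref{eq:model} is global and $X(t)\ne Y(t)$ for $t>0$.

We verify these conditions. With $\rho=|X|$, differentiation along \eqref{eq:model} gives $\bar XD=-\frac14+in$, where $n(0)=-\frac12$, and
\[
 \dot n=\frac12+\frac1{2\rho^2},\qquad|D|=|q_0|e^{(1-\rho^{-2})/2},\qquad
 \frac{\dd}{\dd t}\arg X=\frac1{\rho^2}+\frac1{8\rho^2|D|^2}.
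\]
The product $\rho|D|=(\frac1{16}+n^2)^{1/2}$ is an increasing function of $\rho$. Thus $\rho$ and $|D|$ are bounded below, the solution is global, and $\rho\le1$ exactly when $|n|\le\frac12$. This happens on an interval $[0,t_2]$ with $t_2\le1$. There, $\rho|D|\ge\frac14$ and $|D|\le|q_0|$, so $\rho^{-2}\le5$. We obtain
\[
 0<\frac{\dd}{\dd t}(\arg X-\arg Y)\le6<2\pi\qquad\text{on }[0,t_2].
\]
Hence $X\ne Y$ on $(0,t_2]$, and afterwards $|X|>1=|Y|$.

As $t\to\infty$ in \eqref{eq:model}, we have $|D|\to|q_0|e^{1/2}>\frac12$ and $\mathsf p=n/|D|^2\to\infty$. The inequalities \eqref{eq:outgoing} therefore hold strictly at some finite time. They hold at that time for all small $\eps$, which completes the proof.
\end{proof}

\section{Passage through the collision}\label{sec:passage}

We define real numbers $\sigma,\alpha$ and two length scales by
\begin{equation}\label{eq:scales}
 \sigma+i\alpha=-\frac{2a}\mu=\frac{\eps}{\sqrt3}\Bigl(2-\frac{7i}2\Bigr)+O(\eps^2),\qquad
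 \ell=\nu^\sigma,\qquad\eta=\ell^{1/4}.
\end{equation}
From now on, $\eps$ is fixed so that Proposition~\ref{prop:collapse} holds, $0<\sigma<1/100$, and $\alpha\ne0$. We allow $N\ge0$ additional vortices. We apply the coordinates \eqref{eq:coordinates} to the centers $Z_0,Z_\pm,Z_\star$ and write $y=(y_0,Z_1,\dots,Z_N)$.

In each argument below, all distances between centers remain $\gtrsim\ell\gg\nu^{1/100}$. By continuity, Proposition~\ref{prop:centers} then applies throughout, and its error satisfies $\nu^{3/2}\le\ell^{150}$.

\begin{proposition}\label{prop:emission}
Fix distinct points $y_0^c,\dots,y_N^c$ and nonzero strengths $\kappa_1,\dots,\kappa_N$. There is a solution $z$ of \eqref{eq:HK} on an interval $[0,t_c)$ such that $z_0,z_\pm,z_\star\to y_0^c$ and $z_k\to y_k^c$ for $k\ge1$ as $t\to t_c$. It is self-similar if $N=0$. Extend it by its limit for $t\ge t_c$.

For small $\nu$, there are times $t_\nu\to t_c$, depending continuously on $\nu$, such that $\sup_{[0,t_\nu]}|Z-z|\to0$ and all distances are $\gtrsim\ell$ on $[0,t_\nu]$. At time $t_\nu$,
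\begin{equation}\label{eq:emission}
 X\cdot e=\eta,\qquad|X|\le C_0\eta,\qquad D=\nu^{\sigma+i\alpha}(D_\infty+o(1)),\qquad|Y|=\ell(Y_\infty+o(1)),
\end{equation}
for constants $C_0\ge2$, $D_\infty\ne0$, and $Y_\infty>0$.
\end{proposition}

\subsection{The reference solution}

The four positions have the form $y_0+D\,\pi_k(\Xi)$, with $\pi_k$ smooth. The velocity induced by the other vortices is antiholomorphic near $y_0$, so its differences across the cluster equal $\bar D$ times smooth functions. In the time $s$, the system \eqref{eq:HK} thus becomes
\begin{equation}\label{eq:blowup}
 \Xi'=F_\eps(\Xi)+O(|D|),\qquad D'=\bigl(a_\eps(\Xi)+O(|D|)\bigr)D,\qquad y'=O(|D|),\qquad t'=\eps|D|^2.
\end{equation}
Each $O(|D|)$ denotes a smooth function of $(\Xi,D,y)$ that vanishes at $D=0$.

The point $(\Xi_\eps,0,y^c)$ is an equilibrium of the first three equations. Since $\Re a<0$, its stable subspace projects onto the $D$-plane. By the stable manifold theorem, some orbit with $D\ne0$ converges to it exponentially. For $N=0$, we take the self-similar orbit. We choose a late point of this orbit as the initial datum, and set $s=t=0$ there. This defines $z$ and $t_c=\eps\int_0^\infty|D|^2\dd s$.

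We use the variables $\mathsf x=(\Xi,\Lambda,y,t)$, where $\Lambda=\log D$, and denote the reference orbit by $\mathsf x^0(s)$. It satisfies $\Lambda^0(s)=\Lambda_\infty+as+o(1)$ as $s\to\infty$. Let $\mathcal A(s)$ be the linearization of \eqref{eq:blowup} along $\mathsf x^0$, with propagator $\Phi(s,s')$. Let $\mathsf g(s)$ be the contribution of the field $c_0t^2U$ to $\mathsf x'$, evaluated at $\mathsf x^0(s)$. We have $|\mathsf g(s)|\lesssim|D|^{-4}\lesssim e^{\mu s/2}$.

\begin{lemma}\label{lem:linear}
If the initial datum is chosen late enough, then $|\Phi(s,s')|\lesssim e^{\mu(s-s')}$ for $s\ge s'\ge0$, and
\[
 \mathsf v=\lim_{s\to\infty}e^{-\mu s}\int_0^s\Phi(s,s')\mathsf g(s')\dd s'
\]
exists. Its $\Xi$-component $\mathsf v_\Xi$ is a nonzero eigenvector for the eigenvalue $\mu$ of Proposition~\ref{prop:collapse}.
\end{lemma}

\begin{proof}
The matrix $\mathcal A(s)$ converges exponentially to a matrix $\mathcal A$ that acts only on the $\Xi$-component. Its eigenvalues are zero and those of the linearization of $F_\eps$. Hence $e^{(\mathcal A-\mu)s}$ is bounded for $s\ge0$ and converges to the rank-one spectral projection $\Pi$. With $\widetilde\Phi(s,s')=e^{-\mu(s-s')}\Phi(s,s')$, we have
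\[
 \widetilde\Phi(s,s')=e^{(\mathcal A-\mu)(s-s')}+\int_{s'}^se^{(\mathcal A-\mu)(s-s'')}(\mathcal A(s'')-\mathcal A)\widetilde\Phi(s'',s')\dd s''.
\]
By Gronwall's inequality, $\widetilde\Phi$ is bounded. By dominated convergence, it has a limit $\Pi(s')$ as $s\to\infty$, with range in that of $\Pi$. Therefore $\mathsf v=\int_0^\infty e^{-\mu s'}\Pi(s')\mathsf g(s')\dd s'$.

Now move the initial datum toward the collision. Then $\int_0^\infty|\mathcal A(s)-\mathcal A|\dd s\to0$, so $\Pi(s')\to\Pi$ uniformly. The scale-invariant factor $t^2|D|^{-4}$ is uniformly $O(e^{\mu s/2})$ and converges to its value $\mathsf w(s)$ on the self-similar solution, which is positive for $s>0$. The terms of $U$ involving the other vortices are smaller by a factor $O(|D|)$. Since $\Pi$ depends only on the $\Xi$-component,
\[
 \mathsf v\longrightarrow c_0\Bigl(\int_0^\infty e^{-\mu s}\mathsf w(s)\dd s\Bigr)\,\Pi\bigl(\mathsf U(\Xi_\eps),0,0,0\bigr).
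\]
The $\Xi$-component of this limit is nonzero by Proposition~\ref{prop:collapse}(ii).
\end{proof}

\subsection{Emission of the dipole}

\begin{proof}[Proof of Proposition~\ref{prop:emission}]
We fix the initial datum as in Lemma~\ref{lem:linear}. Let $\mathsf x^\nu(s)$ be the coordinates of $\widetilde Z$ in its own rescaled time, and set $\mathsf h=\mathsf x^\nu-\mathsf x^0$. Then $\mathsf h(0)=0$. While $\mathsf h$ is small, \eqref{eq:fine} gives
\[
 \mathsf h'=\mathcal A(s)\mathsf h+\nu^2\mathsf g(s)+O\bigl(|\mathsf h|^2+\nu^2e^{\mu s/2}|\mathsf h|+\nu^{11/5}\bigr).
\]
Set $s_\nu=\frac2\mu\log\frac1\nu$, so that $e^{as_\nu}=\nu^{\sigma+i\alpha}$. By Duhamel's formula and a continuity argument, there is a constant $s_1$ such that $|\mathsf h(s)|\lesssim\nu^2e^{\mu s}$ on $[0,s_\nu-s_1]$. Inserting this bound into Duhamel's formula once more, we obtain, for fixed $s\le-s_1$,
\[
 \mathsf h(s_\nu+s)=e^{\mu s}(\mathsf v+o(1))+O(e^{2\mu s})\qquad(\nu\to0).
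\]
On bounded intervals around $s_\nu$, the terms $O(|D|)$ and the viscous terms tend to zero. Hence every limit point of $(\Xi,\Lambda-as_\nu)(s_\nu+\cdot)$ solves \eqref{eq:reduced} and satisfies
\[
 \Xi=\Xi_\eps+e^{\mu s}\mathsf v_\Xi+O(e^{2\mu s}),\qquad\Lambda=\Lambda_\infty+as+O(e^{\mu s})\qquad(s\to-\infty).
\]
These conditions determine the solution. Indeed, the difference of two such shapes is $O(e^{2\mu s})$ and grows at most like $e^{\mu s}$ forward in time, so it vanishes. Thus the whole family converges. The limit lies on a branch of the strong unstable manifold, and we take $D_\infty,Y_\infty$ from Proposition~\ref{prop:collapse}(iii). By continuous dependence, the convergence holds on every compact interval of $s$. Since $|\widetilde Z-Z|\ll\ell$, it also holds for $Z$.

Fix $R$ large. At a time $s_\nu+O_R(1)$, we then have $\mathsf p\ge R$, $|X|=O_R(\ell)$, and $|Y|\le4|D|$. Afterwards, as long as $|X|\lesssim\eta$ and $|D|\sim|Y|\sim\ell$, the other vortices and the error in \eqref{eq:coarse} contribute $O(|X|)$ to $\dot X$ and $O(1)$ to $\dot D/D$ and $\dot Y/Y$. Thus \eqref{eq:far} and \eqref{eq:far-pair} hold with $A=2A_0$. By Lemma~\ref{lem:escape}, $X\cdot e$ increases strictly through $\eta$ within a time $O(\ell\eta)$, and $\log D$ and $\log|Y|$ change by $O(1/R)$. Since $|\dot X|\lesssim1/\ell$, we have $|X|\lesssim\eta$ until then. We call the crossing time $t_\nu$. Letting $R\to\infty$, we obtain \eqref{eq:emission}.

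For $s\le s_\nu-s_1$ with $s_1$ large, we have $X\cdot e=|X|^2\Im q/|D|<0$. On the next bounded interval of $s$, we have $|X|\lesssim\ell$. Hence $t_\nu$ is the first time at which $X\cdot e=\eta$. The crossing is strict, so $t_\nu$ is continuous in $\nu$.

Finally, $\mathsf h\to0$ on each fixed interval $[0,s_2]$. From $s_2$ to $s_\nu+O_R(1)$, we have $|D|\lesssim e^{s\Re a}$. By \eqref{eq:blowup} and the estimates above, the diameter of the cluster and the variations of $t$ and $y$ between $s_2$ and $t_\nu$ are $O(e^{s_2\Re a})+o(1)$. The same holds for the reference solution. Letting $s_2\to\infty$, we obtain $t_\nu\to t_c$ and the uniform convergence of $Z$.
\end{proof}

\section{Dipole dynamics after the collision}\label{sec:dipole}

We keep the initial datum of Proposition~\ref{prop:emission}. From here on, we use only \eqref{eq:coarse} and the continuity of $Z$ in $\nu$.

\begin{proposition}\label{prop:steering}
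Assume that $N\ge2$. Let $\bar y$ be a continuation of $y^c$ on $[t_c,T]$ whose coefficients $\theta_{jk}$ are piecewise constant with values in $\{0,1\}$, and set $\bar y=y^c$ before $t_c$. Along some sequence $\nu\to0$, we have $y-\bar y\to0$ and $|D|\sim|Y|\sim\ell$ uniformly on $[t_\nu,T]$, and all distances remain $\gtrsim\ell$.
\end{proposition}

We fix $M>1$ and a compact set $\mathcal K$ of configurations of distinct points, no three on a line. We choose $\vartheta\in(0,\pi/8)$ such that, for $y\in\mathcal K$, the directions from any $y_k$ to the other points make mutual angles of at least $3\vartheta$.

A time $\tau$ is a \emph{departure from $y_k$} if, at that time,
\[
 (P-y_k)\cdot e=\eta,\qquad|P-y_k|\le C_0\eta.
\]
It is \emph{admissible} if also $\tau\le T+1$, $y(\tau)\in\mathcal K$, and $|D|/\ell,|Y|/\ell\in[1/M,M]$. All estimates below are uniform over admissible departures.

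\subsection{Free flight}

Let $\tau$ be an admissible departure from $y_k$. While $\min_j|P-y_j|\ge\eta/2$, we have $\dot P=\frac e{2|D|}+O(\eta^{-1})$ and $\dot D/D=O(\eta^{-2})$. The dipole induces a velocity $O(\ell\eta^{-2})$ and a velocity gradient $O(\ell\eta^{-3})$ at the other vortices, and both tend to zero. Since $\ell=\eta^4$, we obtain, as long as also $t-\tau\lesssim\ell$,
\begin{equation}\label{eq:flight}
 \begin{gathered}
 P(t)=P(\tau)+\frac{t-\tau}{2|D(\tau)|}e(\tau)+O(\eta^2),\qquad D(t)=D(\tau)(1+O(\eta^2)),\\
 y(t)=y(\tau)+O(\ell),\qquad|Y(t)|=|Y(\tau)|(1+O(\ell)).
 \end{gathered}
\end{equation}
In particular, $|P-y_k|\ge\eta-O(\eta^2)$. The flight can therefore be interrupted only near some $y_j$ with $j\ne k$.

\begin{lemma}\label{lem:release}
Along a sequence $\nu\to0$, let $\tau$ be an admissible departure from $y_k$. Assume that $(\tau,y(\tau))$ converges and that the angle between $e(\tau)$ and each $y_j-y_k$, $j\ne k$, is bounded below. Assume also that the solution $\bar y$ of \eqref{eq:HK} with strengths $\hk$, issued from the limit, exists up to time $T$. Then, uniformly on $[\tau,T]$,
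\[
 y-\bar y\to0,\qquad|Y|\sim\ell,\qquad D=D(\tau)(1+o(1)),\qquad\min_j|P-y_j|\ge\eta/2.
\]
Moreover, $|P(t)|\sim1/\ell$ for each fixed $t\in(\lim\tau,T]$.
\end{lemma}

\begin{proof}
Take $L\ge4(1+\sup|\bar y|)$. By \eqref{eq:flight}, the dipole misses the other vortices and reaches $P\cdot e\ge L$ within a time $O(\ell)$. Consider the subsequent interval on which $y$ is close to $\bar y$ and $|D|\sim|Y|\sim\ell$. On it, $|P|\lesssim1/\ell$, so the error in \eqref{eq:coarse} is harmless, and \eqref{eq:far} holds for $X=P$ with a fixed $A$ while $|P|\ge L$. Since $\mathsf p\gtrsim1/\ell$, Lemma~\ref{lem:escape} shows that $P\cdot e$ increases, that $\mathsf p$ grows at rate $\gtrsim\ell^{-2}$, and that $\log D$ varies by $O(\ell)$. Consequently, $\frac{\dd}{\dd t}\log|Y|=O(1)$, with a bound determined by $\bar y$, and $y$ solves the equation for $\bar y$ up to an error $o(1)$. Gronwall's inequality extends this interval to $T$ and gives the assertions.
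\end{proof}

\subsection{Scattering by a vortex}

Fix $j\ge1$. In this subsection, we set $\zeta=(y_j-P)/(\eps D)=x_1+ix_2$ and $\lambda=\kappa_j/\eps$. Then $(P-y_j)\cdot e=\eps|D|x_2$. If the dipole and $y_j$ were alone, they would satisfy exactly, in the time $s$ of \eqref{eq:shape},
\begin{equation}\label{eq:scattering}
 \zeta'=\frac i2+\frac{2i(1+\lambda x_1)}{\bar\zeta^2-1},\qquad\frac{D'}D=\frac{i\lambda}{1-\bar\zeta^2}.
\end{equation}

\begin{lemma}\label{lem:scattering}
For every $m$ with $\lambda m>0$, \eqref{eq:scattering} has a unique orbit with $x_1\to m$ and $x_2\to-\infty$ as $s\to-\infty$. It avoids $\pm1$ and satisfies $x_1\to m$ and $x_2\to+\infty$ as $s\to+\infty$. The total change $\Theta(m)$ of $\arg D$ along it is continuous in $m$, and $|\Theta(m)|\to\infty$ as $m\to0$.
\end{lemma}

\begin{proof}
The reflection $\zeta\mapsto-\bar\zeta$ changes the sign of $\lambda$, so we assume $\lambda>0$. On $x_1\ge0$, the first equation reads
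\[
 \zeta'=\frac{1+\lambda x_1}{2\lambda}\nabla^\perp\log I,\qquad
 I=(1+\lambda x_1)\Bigl|\frac{\zeta-1}{\zeta+1}\Bigr|^{2\lambda}.
\]
Equilibria satisfy $\bar\zeta^2=-3-4\lambda x_1$, so in this half plane they are $\pm i\sqrt3$. The level set $I=1+\lambda m$ meets neither the imaginary axis, where $I=1$, nor the point $1$, where $I=0$. It is therefore a regular curve. Outside a large disc, it consists of two ends, on which $x_1\to m$ and $x_2\to\pm\infty$. The orbit entering through the lower end must leave through the upper one.

We have $\Theta(m)=\lambda\int\Re\frac1{1-\zeta^2}\dd s$. On the ends, the integrand is $O(x_2^{-2})$ and $x_2'\to\frac12$, so $\Theta$ is continuous. The integrand is negative only where $x_1^2>1+x_2^2$. The set
\[
 \{x_1>0,\ x_1^2\ge1+x_2^2,\ 1\le I\le1+\lambda\}
\]
is compact and contains no equilibrium. We cover it by finitely many flow boxes, each meeting any level set in at most one arc. The time spent in it is thus bounded for $0<m\le1$. On the other hand, as $m\to0$, the orbit follows the lower half axis toward the equilibrium $-i\sqrt3$. It spends an unbounded time there, with integrand close to $\frac14$. Hence $\Theta(m)\to\infty$.
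\end{proof}

For each $j\ge1$, we fix a compact interval $[m_j^-,m_j^+]$ in $\{\lambda m>0\}$ such that
\begin{equation}\label{eq:sweep}
 |\Theta(m_j^+)-\Theta(m_j^-)|\ge8\pi.
\end{equation}

\begin{lemma}\label{lem:encounter}
Assume that a flight \eqref{eq:flight} reaches $(P-y_j)\cdot e=-\eta$ with $x_1=m\in[m_j^-,m_j^+]$. Then $(P-y_j)\cdot e$ first reaches $\eta$ after a further time $O(\ell\eta)$. It crosses this value strictly, and the crossing is a departure from $y_j$. During the encounter, $|D|\sim|Y|\sim\ell$, all distances are $\gtrsim\ell$, $|P-y_j|\lesssim\eta$, and $y$ changes by $O(\ell)$. The total change of $\arg D$ is $\Theta(m)+o(1)$.
\end{lemma}

\begin{proof}
The remaining vortices induce a Lipschitz velocity near $y_j$. Together with the error in \eqref{eq:coarse}, they add $O(\ell^2\av\zeta)$ to the first equation of \eqref{eq:scattering} and $O(\ell^2)$ to the second. For bounded $x_1$ and $R\le|x_2|\lesssim\eta/\ell$, we thus have
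\[
 \zeta'=\frac i2+O(x_2^{-2}+\ell\eta),\qquad\frac{D'}D=O(x_2^{-2}+\ell^2).
\]
For $R$ large, $x_2$ increases to $-R$ within a rescaled time $O(\eta/\ell)$, while $x_1$ and $\log D$ change by $O(R^{-1}+\eta^2)$. The point $\zeta$ then lies on an orbit of Lemma~\ref{lem:scattering} with parameter $m+O(R^{-1}+\eta^2)$. By continuous dependence, the solution follows this orbit up to $x_2=R$ with error $o(1)$. The displayed estimates then apply again until $\eps|D|x_2=\eta$, and they show that this crossing is strict. Letting $\nu\to0$ and then $R\to\infty$, we obtain the change of $\arg D$.

Finally, $y_j'=O(\ell\av\zeta^{-2}+\ell^2)$ has integral $O(\ell)$. The other components of $y$ and $\log|Y|$ have bounded derivatives in $t$.
\end{proof}

\subsection{Selection of the viscosity}

The motion between a departure $\tau$ from $y_k$ and a departure $\tau'$ from $y_j$ is called a \emph{leg from $k$ to $j$} if it consists of a flight \eqref{eq:flight} followed by an encounter as in Lemma~\ref{lem:encounter}. For a leg,
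\begin{equation}\label{eq:leg}
 e(\tau)=\frac{y_j-y_k}{|y_j-y_k|}+o(1),\qquad\tau'-\tau=2|D(\tau)|\,|y_j-y_k|\,(1+o(1)).
\end{equation}

A compact interval $J$ of viscosities is \emph{aimed from $k$ to $j$} if there are departures $\tau(\nu)$ from $y_k$, continuous in $\nu\in J$, such that the angle from $y_j-y_k$ to $e$ at time $\tau(\nu)$ maps $J$ onto $[-\vartheta,\vartheta]$.

\begin{lemma}\label{lem:nested}
Let $J$ be aimed from $k$ to $j\ge1$, with admissible departures and $\sup J$ sufficiently small. For every $j'\ne j$, $J$ contains an interval $J'$ aimed from $j$ to $j'$. For $\nu\in J'$, the two departures are joined by a leg from $k$ to $j$.
\end{lemma}

\begin{proof}
By the choice of $\vartheta$, the flight avoids all vortices other than $y_j$ and $y_k$. During the flight, $(P-y_j)\cdot e$ has derivative $\frac1{2|D|}+O(\eta^{-2})>0$. It reaches $-\eta$ at a time continuous in $\nu$, and $|P-y_j|\ge\eta$ until then. Let $m(\nu)$ be the value of $\Re((y_j-P)/(\eps D))$ at that time. When the initial angle is $\pm\vartheta$, the dipole passes on opposite sides of $y_j$ at a distance $\gtrsim1$. The corresponding values of $m$ have opposite signs and size $\gtrsim1/\ell$. Hence $m$ maps some subinterval onto $[m_j^-,m_j^+]$.

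On this subinterval, Lemma~\ref{lem:encounter} gives a departure $\tau'(\nu)$ from $y_j$, continuous in $\nu$. At that time, a continuous determination of the angle from $y_{j'}-y_j$ to $e$ is
\[
 \arg\frac{y_j-y_k}{y_{j'}-y_j}+\Theta(m(\nu))+o(1).
\]
The first term is constant if $j'=k$. Otherwise it avoids $\pi\mathbb Z$, because no three points lie on a line. By \eqref{eq:sweep}, the angle varies by more than $6\pi$. Some subinterval $J'$ is therefore mapped onto $[-\vartheta,\vartheta]$ modulo $2\pi$.
\end{proof}

The smallness required in Lemma~\ref{lem:nested} depends on $M$ and $\mathcal K$, but not on the length of $J$ or on the number of earlier legs.

\subsection{The averaged equation}

Let $\widehat{\mathcal H}$ be the Hamiltonian for the strengths $\hk$, and set
\[
 \mathsf d(y)=|D_\infty|\exp\Bigl(\frac{\widehat{\mathcal H}(y^c)-\widehat{\mathcal H}(y)}{\eps^2}\Bigr).
\]

\begin{lemma}\label{lem:averaging}
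Along a sequence $\nu\to0$, assume that $[t_\nu,\tau_\nu]$ consists of consecutive legs, each beginning with an admissible departure. Let $\theta_{jk}^\nu$ be the indicator of the times spent on legs between $j$ and $k$. After passing to a subsequence, $\tau_\nu$ converges, $\theta^\nu$ converges weakly-$*$ to some $\theta$, and $y$ converges uniformly to a solution of \eqref{eq:modified}. Moreover, uniformly over all the departures, including the last,
\begin{equation}\label{eq:sizes}
 |Y|=\ell(Y_\infty+o(1)),\qquad|D|=\ell(\mathsf d(y)+o(1)).
\end{equation}
\end{lemma}

\begin{proof}
Each leg lasts a time $\sim\ell$ and changes $y$ by $O(\ell)$. Thus a subsequence of $y$ converges uniformly to a Lipschitz path.

The dipole stays at distance at least $\eta/2$ from $y_0$. With $S=\sum_{k\ge1}\kappa_k(y_0-y_k)^{-2}$, we therefore have
\[
 \dot Y=\frac i{(1+\eps^2)\bar Y}-i\bar S\bar Y+o(\ell).
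\]
Multiplying by $Y$, we see that $Y/\bar Y$ is the derivative of a function of size $O(\ell^2)$, up to an error $O(\ell^2)$. Hence $Y/\bar Y\to0$ weakly-$*$. Since $\frac{\dd}{\dd t}\log|Y|=\Re(iSY/\bar Y)+o(1)$ and $S$ converges uniformly, we obtain the first estimate in \eqref{eq:sizes}. Next, $|\frac{\dd}{\dd t}\mathcal H(Z)|\lesssim\nu^{3/2}/\ell$. At a departure,
\[
 \mathcal H(Z)=\widehat{\mathcal H}(y)+\eps^2\log\frac{2\eps|D|}{(1+\eps^2)|Y|}+O(\ell/\eta).
\]
Comparing with time $t_\nu$, we obtain the second estimate in \eqref{eq:sizes}.

For $\phi\in C_c^\infty(\R^2)$, the function $H_\phi(x,x')=(\nabla\phi(x)-\nabla\phi(x'))\cdot K(x-x')$ is bounded. By \eqref{eq:coarse},
\begin{equation}\label{eq:weak}
 \frac{\dd}{\dd t}\sum_k\kappa_k\phi(Z_k)=\sum_{j<k}\kappa_j\kappa_kH_\phi(Z_j,Z_k)+o(1),
\end{equation}
where the sums include all $N+4$ vortices. The differentiated sum equals $\sum_{k=0}^N\hk_k\phi(y_k)+O(\ell)$. Encounters occupy a total time $O(\eta)$ and can be discarded. During flights, the interactions of $Z_+$ and $Z_-$ with any other vortex cancel up to $O(\ell/\eta)$. The term $H_\phi(Z_0,Z_\star)$ equals $\nabla^2\phi(y_0)[n,n^\perp]+O(\ell)$, where $n=Y/|Y|$. This expression is real-linear in $n^2=Y/\bar Y$, so it tends weakly to zero.

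It remains to treat the interaction inside the dipole. Since $Z_+-Z_-$ has direction $e^\perp$,
\[
 \kappa_+\kappa_-H_\phi(Z_+,Z_-)=\eps^2\nabla^2\phi(P)[e,e^\perp]+O(\ell).
\]
By \eqref{eq:flight} and \eqref{eq:leg}, its mean over a leg from $k$ to $j$ is
\[
 \eps^2\frac{(\nabla\phi(y_j)-\nabla\phi(y_k))\cdot e^\perp}{|y_j-y_k|}+o(1)=\eps^2H_\phi(y_j,y_k)+o(1).
\]
Passing to the limit in \eqref{eq:weak}, we obtain
\[
 \frac{\dd}{\dd t}\sum_{k=0}^N\hk_k\phi(y_k)=\sum_{0\le j<k\le N}\bigl(\hk_j\hk_k+\eps^2\theta_{jk}\bigr)H_\phi(y_j,y_k).
\]
Locally in time, we take $\phi$ linear near one vortex and zero near the others. This gives \eqref{eq:modified}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:steering}]
Let $t_c=T_0<\dots<T_L=t_r$ be a partition such that $\theta_{j_lk_l}=1$ on $(T_{l-1},T_l)$. We choose $\mathcal K$ to be a neighborhood of $\bar y([t_c,t_r])$. We choose $M$ such that $Y_\infty$ and all values of $\mathsf d$ on $\mathcal K$ lie in $[2/M,M/2]$.

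Since $\alpha\ne0$, there is a geometric sequence $\nu_n\to0$ for which $-i\nu_n^{i\alpha}D_\infty$ has the direction of $y_1^c-y_0^c$. By \eqref{eq:emission}, for large $n$ the set $\{\nu:|\alpha\log(\nu/\nu_n)|\le2\vartheta\}$ contains an interval aimed from $0$ to $1$, with admissible departures $t_\nu$.

We prescribe the following itinerary. The first leg goes from $0$ to $1$. Then, for $l=1,\dots,L$, the dipole makes at most one connecting leg to $j_l$, followed by a block of
\[
 \mathcal N_l=\Bigl\lfloor\nu_n^{-\sigma}\int_{T_{l-1}}^{T_l}\frac{\dd t}{2\,\mathsf d(\bar y)\,|\bar y_{j_l}-\bar y_{k_l}|}\Bigr\rfloor
\]
legs between $j_l$ and $k_l$. Lemma~\ref{lem:nested} gives nested intervals of viscosities that realize this itinerary, as long as all departures are admissible. By \eqref{eq:emission} and \eqref{eq:leg}, we have $\nu/\nu_n\to1$ on these intervals once the first leg is completed.

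Consider any sequence of viscosities in these intervals, together with any completed initial parts of the itinerary. We pass to a limit by Lemma~\ref{lem:averaging}, and we may assume that the ends of the blocks converge. During the $l$th block, the limit $y$ solves \eqref{eq:modified} with $\theta_{j_lk_l}=1$. By \eqref{eq:leg} and \eqref{eq:sizes}, the number of legs made in this block, multiplied by $\ell$, converges to the integral of $(2\,\mathsf d(y)|y_{j_l}-y_{k_l}|)^{-1}$ over the elapsed time. The connecting legs take a time $O(\ell)$. The integrand is positive and solutions of \eqref{eq:modified} are unique. By induction on $l$, we conclude that $y=\bar y$, that the $l$th block cannot last beyond $T_l$, and that it ends at $T_l$ if it is completed.

Together with \eqref{eq:sizes}, this shows that the last departure is admissible for large $n$. There can therefore be no first non-admissible departure, and the entire itinerary is realized for all large $n$. It ends at a time $t_r+o(1)$, with $y=\bar y(t_r)+o(1)$. In the last aimed interval, we choose a viscosity for which the angle equals $\vartheta$. The heading then makes an angle at least $\vartheta$ with the direction of every other vortex. Lemma~\ref{lem:release} gives the convergence on the remaining interval.
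\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

By \eqref{eq:coarse}, whenever Proposition~\ref{prop:centers} applies,
\begin{equation}\label{eq:to-measures}
 \Bigl\|\omega^\nu-2\pi\sum_k\kappa_k\delta_{Z_k}\Bigr\|_*\lesssim\sqrt\nu,\qquad
 \Bigl\|\omega^\nu-2\pi\sum_{k=0}^N\hk_k\delta_{y_k}\Bigr\|_*\lesssim\sqrt\nu+|D|+|Y|.
\end{equation}
We use the first bound before $t_\nu$ and the second after $t_\nu$. The limit measures in both theorems are continuous in time for $\|\cdot\|_*$, so the difference between $t_\nu$ and $t_c$ has no effect.

\begin{proof}[Proof of Theorem~\ref{thm:merger}]
We apply Proposition~\ref{prop:emission} with $N=0$ and $y_0^c=0$. The time $t_\nu$ is an admissible departure from $y_0$, for suitable $M$ and $\mathcal K$. The angle condition in Lemma~\ref{lem:release} is empty, and $\bar y=0$. The lemma therefore applies to every sequence $\nu\to0$ and every $T$. With \eqref{eq:to-measures}, this proves \eqref{eq:merger}, and \eqref{eq:coarse} gives the $L^1$ estimate.

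The first moment of $\omega^\nu$ is conserved and vanishes. Thus $(1+\eps^2)y_0+2\eps^2D=0$, and $|y_0|\lesssim\ell$. The estimates \eqref{eq:micro} now follow from \eqref{eq:coordinates} and Lemma~\ref{lem:release}. Finally, the parabolic scaling of \eqref{eq:NS} preserves the viscosity and the circulations, and we use it to normalize $t_c=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:failure}]
We take $z$ from Proposition~\ref{prop:emission}. By \eqref{eq:emission}, the heading at $t_\nu$ is $-i\nu^{i\alpha}D_\infty/|D_\infty|+o(1)$. There are exactly $N$ values of $\nu^{i\alpha}$ for which the leading term points from $y_0^c$ to another vortex. If $\nu_n^{i\alpha}$ stays away from these values, Lemma~\ref{lem:release} and \eqref{eq:to-measures} give (ii).

For piecewise constant coefficients with values in $\{0,1\}$, assertion (i) follows from Propositions~\ref{prop:emission} and \ref{prop:steering} and \eqref{eq:to-measures}. For general $\theta$, we divide $[t_c,t_r]$ into short intervals. Within each of them, we activate the pairs $\{j,k\}$ in turn, for a time equal to the integral of $\theta_{jk}$ over that interval. The resulting coefficients converge weakly-$*$ to $\theta$ as the mesh tends to zero. Since \eqref{eq:modified} is affine in $\theta$, the corresponding solutions converge uniformly to $y$ on $[t_c,T]$. In particular, they are continuations when the mesh is small. Each is the limit along a sequence of viscosities, and a diagonal choice proves \eqref{eq:failure}.
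\end{proof}

\end{document}
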